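\documentclass[10pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=3cm]{geometry}

\newtheorem{introthm}{Theorem}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prp}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{eg}[subsection]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\Ob}{\overline{\cO}}
\newcommand{\Sh}{\operatorname{Sh}}
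\newcommand{\tSh}{\widetilde{\Sh}}
\newcommand{\tS}{\widetilde{\cS}}
\newcommand{\tXi}{\widetilde{\Xi}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\trop}{\operatorname{trop}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Lie}{\operatorname{Lie}}

\begin{document}
\title[Toroidal compactifications]{Toroidal Compactifications of Integral Models of Shimura Varieties of Arbitrary Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct toroidal compactifications of integral models for Shimura varieties of every type, the exceptional ones included, at every prime and every neat level. The only input is a polarized model of the open Shimura variety with Hecke correspondences at one auxiliary prime, and we show that such models always exist. No moduli interpretation is used. The proof goes through bounded denominators for Fourier--Jacobi expansions and a $p$-adic uniformization of the locus of bad reduction.
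\end{abstract}
\maketitle

\section*{Introduction}

\subsubsection*{Shimura varieties without abelian varieties}
Let $(G,X)$ be a Shimura datum with reflex field $E$, and let $K\subset G(\mathbb{A}_f)$ be a neat compact open subgroup. Fix a prime $p$ and a place $v\mid p$ of $E$. Put $F=E_v$, with ring of integers $\cO$, and write $\Sh_K$ for the Shimura variety over $F$. We make the usual assumption that the connected center of $G$ is isogenous to the product of a split torus and a compact one. It holds for all adjoint data and all data of Hodge type.

The toroidal compactifications of $\Sh_K$ are due to Ash--Mumford--Rapoport--Tai \cite{AMRT} and Pink \cite{Pi}. Integral versions were built by Faltings and Chai in the Siegel case \cite{FC}, and by Lan in the PEL case \cite{La1,La2}. Madapusi Pera \cite[Theorem 1]{MP} treated Shimura varieties of Hodge type at all primes. Wu \cite{Wu} extended his theorem to abelian type, and Mao and Wu \cite{MW} proved that the results are canonical at quasi-parahoric level. All these constructions rest on degenerating abelian varieties.

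Less is known beyond abelian type. For sufficiently large $p$, Bakker, Shankar and Tsimerman \cite{BST} obtain canonical models, together with compactifications, by spreading out. Madapusi and Youcis \cite{MY} construct canonical models of the open varieties of pre-abelian type at odd primes of hyperspecial level. In this paper we remove the restriction on the type of $(G,X)$ from the theorem of \cite{MP}, without imposing one on $p$.

\subsubsection*{Integral models}
Let $S$ be a finite non-empty set of primes with $p\notin S$, and suppose that $K=K_SK^S$ with $K_S\subset H:=\prod_{\ell\in S}G(\Q_\ell)$. The group $H$ acts on the limit $\tSh$ of the varieties $\Sh_{K'}$, for $K'=K'_SK^S\subset K$. Call $K'$ \textbf{small} if its projection to $G(\Q_\ell)$ is neat for each $\ell\in S$.

Given a normal model $\cS_K$ of $\Sh_K$ over $\cO$, let $\cS_{K'}$ be its normalization in $\Sh_{K'}$, and let $\tS$ be the limit of these. We call $\cS_K$ a \textbf{polarized $S$-model} if the following hold.
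\begin{enumerate}
\item[(M1)] The action of $H$ extends to $\tS$, and $\tS\to\cS_{K'}$ is pro-\'etale for small $K'$.
\item[(M2)] $\tS(R)=\tSh(R[1/p])$ for every discrete valuation ring $R$ of mixed characteristic over $\cO$.
\item[(M3)] Some ample automorphic line bundle $L$ (see \ref{forms}) extends to an $H$-equivariant line bundle $\cL$ on $\tS$. Moreover, $\tS$ is covered by affine open sets $\{f\ne0\}$, where $f\in H^0(\tS,\cL)$ is a cusp form.
\end{enumerate}
The first two conditions are the usual ones; cf.~\cite{PR}. The models of \cite{MP} satisfy all three for every $S$, with $\cL$ a power of the Hodge bundle.

\begin{introthm}\label{A}
Suppose that $G^{\mathrm{ad}}_{\Q_\ell}$ has no anisotropic factor for any $\ell\in S$. Then $\Sh_K$ has a polarized $S$-model.
\end{introthm}

The conditions on $S$ exclude only finitely many primes. Thus every $\Sh_K$ has such a model at every place $v$.

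\subsubsection*{Compactifications}
Our main result is the following. Its precise form is Theorem \ref{main}.

\begin{introthm}\label{B}
Let $\cS_K$ be a polarized $S$-model, and let $\Sigma$ be a smooth projective cone decomposition. Then $\cS_K$ is open in a normal algebraic space $\cS^\Sigma_K$, proper and flat over $\cO$, with generic fiber $\Sh_K^\Sigma$ and with the following properties.
\begin{enumerate}
\item The boundary is the support of a relative effective Cartier divisor. The stratification of $\Sh^\Sigma_K$ extends to $\cS^\Sigma_K$, with normal flat strata.
\item The completion along each stratum is that of a toric embedding of a scheme $\cX_\Phi$. Here $\cX_\Phi$ is a model of the mixed Shimura variety at the cusp, on which the torus of the cusp acts with finite stabilizers.
\item The $\cX_\Phi$ are torus torsors if $\cS_K$ is smooth, and in general after normalizing $\cS_K$ in a suitable deeper level. In both cases every complete local ring of $\cS_K^\Sigma$ at a geometric point is isomorphic to one of $\cS_K$.
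\end{enumerate}
\end{introthm}

In particular, a smooth polarized model has smooth compactifications with normal crossings boundary.

The finite stabilizers in (2) cannot be avoided at arbitrary level. They occur already for a modular curve (Example \ref{example}), so the torsor assertion in \cite[3.7.2 and 4.1.5(4)]{MP} also needs a restriction on the level at $p$.

\subsubsection*{Uniformization}
Call a point of $\Sh_K(\Fb)$ \textbf{good} if its Galois representation with values in $K_S$ is potentially unramified, and \textbf{bad} otherwise. The good points are the integral points of any polarized $S$-model. The next result takes the place of the Raynaud--Mumford uniformization of abelian varieties. See Theorems \ref{denominators} and \ref{unif}.

\begin{introthm}\label{C}
Fourier--Jacobi expansions of logarithmic pluricanonical forms are $p$-adically bounded. The formal boundary charts of $\Sh^\Sigma_K$ therefore converge on explicit $p$-adic domains. The quotients of these domains by the arithmetic groups of the cusps partition the set of bad points.
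\end{introthm}

\subsubsection*{What is not proved}
One would like the models of Theorem \ref{A} to carry an action of all of $G(\mathbb{A}_f^p)$. We obtain Hecke operators only at a finite set of primes prescribed in advance, because we need the covers in the tower to have degree prime to $p$. We do not claim that these models are canonical, or smooth at hyperspecial level. We do not construct a minimal compactification.

\subsubsection*{The main difficulty}
In \cite{MP} the compactification exists from the start, as a normalization, and the task is to describe it. Here there is no ambient space. We must give the formal charts integral structures, algebraize them, and glue them.

Two Hecke operators at a prime $\ell\in S$ do this work. Averaging over translations at a cusp removes the terms that precede a chosen Fourier--Jacobi coefficient; this is the classical twisting of $q$-expansions. A contracting element then moves the chosen coefficient as close to the constant term as we like. Both operators preserve $p$-integrality. Together they reduce the boundedness of the coefficients to Cauchy's inequality on a small disc. The first one also produces ratios of integral forms that are monomials times units, and these serve as algebraic coordinates at the boundary.

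\subsubsection*{Ingredients for the proofs}
Section 1 contains general lemmas on models, and \S2 recalls the theory in characteristic $0$. Theorem \ref{C} is proved in \S3. The use there of Hecke translates defined over a fixed field goes back to Tate's finiteness argument, which is applied to Shimura varieties in \cite{BST}. For pre-abelian type, the locus of good points was studied by Imai and Mieda \cite{IM}.

Theorem \ref{A} is proved in \S4. The argument for \'etaleness is modeled on Chai's work on Hecke-stable subvarieties \cite{Ch} and on Furstenberg's proof of the Borel density theorem \cite{Fu}. Section 5, which is independent of \S4, proves Theorem \ref{B}.

\section*{Conventions}
\begin{enumerate}
\item $\Ob$ is the ring of integers of $\Fb$, and $F^{\nr}\supset\cO^{\nr}$ are the maximal unramified extension and its ring of integers. $F'$ denotes a finite extension of $F$, with ring of integers $\cO'$ and uniformizer $\varpi$. We normalize $|p|=p^{-1}$.
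\item A \textbf{model} of an $F$-variety is a normal, flat, separated $\cO$-scheme of finite type with that generic fiber. An $\Fb$-point is \textbf{integral} if it extends to an $\Ob$-point.
\item $\Z_S=\prod_{\ell\in S}\Z_\ell$ and $\Q_S=\Z_S\otimes\Q$. We suppress Tate twists. We put $d=\dim\Sh_K$.
\item \emph{Abhyankar's lemma} means the following \cite[XIII 5.2]{SGA1}. Let $x_1,\dots,x_r$ be part of a regular system of parameters in a strictly henselian regular local ring. Then a Galois cover of the locus $x_1\cdots x_r\neq0$, of degree prime to the residue characteristic, is split by extracting roots of the $x_i$.
\end{enumerate}

\section{Towers and their models}

\subsection{}\label{lifting}
On a flat $\cO$-scheme of finite type, every closed point of the special fiber lifts to an $\Ob$-point whose generic point lies in any given dense open set. We will use two consequences.

First, if the scheme is normal, a section of a line bundle over the generic fiber extends if and only if it is integral at all integral points. Second, consider a separated morphism of such schemes that is proper on generic fibers. It is proper provided that, in some dense open subset of the source, every $\Fb$-point with integral image is integral. To see this, compactify the morphism.

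\begin{lem}\label{rigid}
Let $\cV,\cV'$ be models of $V,V'$, with line bundles $\cL,\cL'$, and suppose that $\cL'$ is ample. Let $\varphi:V\to V'$ carry integral points to integral points. Suppose given an isomorphism $\varphi^*\cL'\simeq\cL$ over $V$ that matches the two lattices at each integral point. Then $\varphi$ extends to a morphism $\cV\to\cV'$.
\end{lem}
\begin{proof}
By \ref{lifting}, the normalized closure of the graph is proper over $\cV$, and the two line bundles agree on it. So $\cL'$ is both ample and trivial on its fibers over $\cV$. These fibers are therefore finite, and Zariski's main theorem applies.
\end{proof}

\subsection{}
Let $V$ be a smooth quasi-projective $F$-variety. A \textbf{tower} over $V$ is a pro-\'etale torsor $\widetilde V\to V$ under a torsion-free compact subgroup $\Gamma$ of some $\mathrm{GL}_n(\Q_S)$. The order of $\Gamma$ is divisible only by primes in $S$.

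A point of $V(\Fb)$ is \textbf{good} if inertia acts trivially on its fiber. As $\Gamma$ is torsion-free, this does not depend on the field of definition. The tower is \textbf{ramified at infinity} if it is ramified on every $\Fb((x))$-point of $V$ that does not extend to $\Fb[[x]]$. We assume this for the rest of the section.

\begin{prp}\label{W}
There is a normal, flat, quasi-projective $\cO$-scheme $\cW$, with a proper birational map $\cW_F\to V$, such that:
\begin{enumerate}
\item the tower extends to a $\Gamma$-torsor $\widetilde\cW\to\cW$;
\item if $R$ is a discrete valuation ring over $\cO$, then a point of $\cW$ with values in its fraction field extends to $R$ if and only if this torsor is unramified on it.
\end{enumerate}
\end{prp}
\begin{proof}
Embed $V$ as a dense open in a flat projective $\cO$-scheme $\overline\cV$. By \cite[6.5]{dJ} there is a regular projective alteration $\cT\to\overline\cV$ in which the preimage of $V$ is the complement of a strict normal crossings divisor $\sum D_i$.

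Consider a geometric point lying on exactly the $D_i$ with $i\in I$. By Abhyankar's lemma, the tower is given near it by a homomorphism $\theta:\Z_S^I\to\Gamma$. A discrete valuation centered there, meeting the $D_i$ with multiplicities $n=(n_i)$, has inertia generated by $\theta(n)$. The group $\Z^I\cap\ker\theta$ is the set of lattice points of a rational subspace, which depends only on the connected stratum. After blowing up strata, we may assume that each of these finitely many subspaces meets the positive orthant in a face.

Let $\cT^\circ$ be the complement of those $D_i$ along which the tower ramifies. The tower extends over $\cT^\circ$, and it ramifies on every trait with generic point in $\cT^\circ$ and closed point outside. Since it is ramified at infinity, $\cT^\circ_F$ is the preimage of $V$.

By flattening \cite{RG}, there are normal projective modifications $\overline\cW\to\overline\cV$ and $\cT_1\to\cT$ with a finite surjection $\cT_1\to\overline\cW$. The inertia group at a point of $\cT_1$ is trivial exactly when the point lies over $\cT^\circ$. It has finite index in the inertia group at the image point, so the two are trivial together. Hence the locus $\cW\subset\overline\cW$ of trivial inertia is open, and has the same preimage in $\cT_1$ as $\cT^\circ$. It has the required properties.
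\end{proof}

These properties are preserved by normalized blow-ups of $\cW$. The good points of $V$ are the images of the integral points of $\cW$, so they form a bounded set in the sense of \cite[\S1.1]{BLR}. Since $V$ is smooth, its $F'$-points lift to $\cW_F$, so the good points in $V(F')$ form a compact set.

\begin{lem}\label{finite}
Let $L$ be a line bundle on $V$. Let $N\subset H^0(\widetilde V,L)$ be a $\Gamma$-stable $\cO$-module without base points, uniformly bounded at the good points. Then we can choose $\cW$, and an extension $\cL$ of $L$ to it, so that $N\subset H^0(\widetilde\cW,\cL)$ and a finite subset of $N$ generates $\cL$.
\end{lem}
\begin{proof}
Choose $\cW$ with some extension $\cL_0$ of $L$. By \ref{lifting}, $N\subset p^{-c}H^0(\widetilde\cW,\cL_0)$ for some $c$. Each finitely generated $\Gamma$-stable submodule of $N$ generates a subsheaf that descends to a coherent subsheaf of $p^{-c}\cL_0$ on $\cW$. As $\cW$ is noetherian, one of these subsheaves contains all the others. Blow it up and normalize.
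\end{proof}

\begin{lem}\label{contract}
Let $V\to\PP^n_F$ be a quasi-finite morphism that induces a morphism $\cW\to\PP^n_\cO$ with proper fibers. Let $\overline\cV$ be the normalization in $V$ of the closure of its image. Then the image $\cV$ of $\cW$ in $\overline\cV$ is open, and $\cW\to\cV$ is proper. In particular, $\cV$ is a model of $V$ whose integral points are the good points.
\end{lem}
\begin{proof}
Compactify $\cW\to\overline\cV$ to a proper birational map $\overline\cW\to\overline\cV$. Its fibers are connected, and each meets $\cW$ in an open and closed subset. So $\cW$ is a union of fibers.
\end{proof}

\section{Toroidal compactifications in characteristic $0$}

Unless otherwise stated, levels are small and $K^S$ is fixed. Then $\tSh\to\Sh_K$ is a tower with group $K_S$. For the material recalled here, see \cite[Ch.~3, 4, 6, 12]{Pi} and the summary in \cite[\S2.1]{MP}.

\subsection{}
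A \textbf{cusp} is a cusp label representative $\Phi=(P,X^+,g)$ with $P\ne G$. It determines subgroups $W\subset U\subset Q\subset P$, where $U$ is the unipotent radical of $P$ and $W$ is the center of $U$. It also determines mixed Shimura varieties
\[
\Xi_\Phi\to C_\Phi\to Y_\Phi
\]
for the groups $Q$, $Q/W$ and $Q/U$. The first map is a torsor under a split torus $\bE$, whose cocharacter group $\bB$ is a lattice in $W(\Q)$. The second is a torsor under an abelian scheme. The center of $Q/U$ again satisfies our assumption. There is a distinguished open convex cone $\bH\subset\bB\otimes\mathbb{R}$. We drop the subscript $\Phi$ when no confusion can arise.

Tildes denote limits over $K_S$. Conjugation by $g$ identifies the $\Q_S$-points of $W\subset U\subset Q$ with subgroups $W_\Phi\subset U_\Phi\subset H_\Phi$ of $H$. The group $H_\Phi$ acts on $\tXi$, and $\tXi\to\Xi$ is a tower with group $K_S\cap H_\Phi$.

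An \textbf{equivalence} of level $K$ from $\Phi$ to $\Phi'$ is given by $\gamma\in G(\Q)$, $q\in Q'(\mathbb{A}_f)$ and $k\in K$, with $\gamma P\gamma^{-1}=P'$ and $\gamma g=qg'k$, subject to a condition on components \cite[2.1.14]{MP}. It induces an isomorphism $\tXi_\Phi\simeq\tXi_{\Phi'}$ that descends to level $K$.

Cone decompositions $\Sigma$ will be admissible, complete, projective, simplicial and without self-intersections. Smooth ones exist. In a pair $(\Phi,\sigma)$, the cone $\sigma$ belongs to $\Sigma$ and its relative interior $\sigma^\circ$ lies in $\bH$. Let $\Xi_\Phi(\sigma)$ be the twisted torus embedding, and let $Z(\Phi,\sigma)$ be its closed stratum.

\begin{thm}[{\cite[12.4]{Pi}; see \cite[2.1.20, 2.1.27, 2.1.29]{MP}}]\label{pink}
The boundary of the projective variety $\Sh_K^\Sigma$ is stratified by the $Z(\Phi,\sigma)$, where $(\Phi,\sigma)$ runs over the finitely many equivalence classes. The completions of $\Sh^\Sigma_K$ and of $\Xi_\Phi(\sigma)$ along $Z(\Phi,\sigma)$ are isomorphic, compatibly with equivalences, Hecke operators, and changes of $K$ and $\Sigma$. A self-equivalence of $\Phi$ that preserves $\sigma$ acts trivially on $\Xi_\Phi$.
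\end{thm}

\subsection{}\label{hecke}
The following facts can be read off from the complex uniformization. Fix $\ell\in S$.
\begin{enumerate}
\item For $h\in H_\Phi$ and $a\in\widetilde\bE$ we have $(a\xi)h=a^{r(h)}(\xi h)$. Here $r:H_\Phi\to\Q_{>0}$ is a homomorphism that is trivial on compact subgroups.
\item On each connected component of $\tXi_{F^{\nr}}$, the group $W_\Phi$ acts by translations. They are given by an isomorphism of $W_\Phi$ with the rational $S$-adic Tate module of $\bE$, which matches $K_S\cap W_\Phi$ with the integral one.
\item $U_\Phi$ acts trivially on $\widetilde Y_\Phi$. Each of its orbits maps onto a coset of the $S$-power torsion in a fiber of $C_\Phi\to Y_\Phi$.
\item Let $w:\mathbb{G}_m\to Q$ be a weight cocharacter, so that $\Lie U$ has weights $-1$ and $-2$. Its image in $Q/U$ is central. So for a suitable power $n>1$ of $\ell$, the element $t=w(n)\in H_\Phi$ acts trivially on $\widetilde Y_\Phi$. We have $r(t)=n^2$, and $h\mapsto t^{-1}ht$ contracts the $\ell$-component of $U_\Phi$.
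\item The monodromy filtration of any element of $\bH$ is split by $w$; cf.~\cite[III.4]{AMRT}. In particular, such an element determines $P$, and determines $w$ up to conjugation by $U$.
\end{enumerate}

\subsection{}\label{arcs}
Let $\alpha$ be an $F'[[x]]$-point of $\Sh^\Sigma_K$ with generic point in $\Sh_K$ and closed point $z\in Z(\Phi,\sigma)$. By Theorem \ref{pink} we can write $\alpha=\lambda(x)\xi(x)$, with $\lambda\in\bB\cap\sigma^\circ$ and $\xi(x)\in\Xi(F'[[x]])$. We call $\xi(0)$ the \textbf{leading term} of $\alpha$. If the divisor of a rational function is supported on the boundary near $z$, then the leading coefficient of its pull-back along $\alpha$ depends only on $\xi(0)$.

Over the formal chart, $\tSh$ is induced from $\tXi$. So the geometric monodromy along $\alpha$ is generated by $\lambda$. After we adjoin the roots of $x$, the tower over $\alpha$ is induced from the tower over $\xi(0)$.

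\begin{lem}\label{infinity}
The towers over $\Sh_K$ and $\Xi_\Phi$ are ramified at infinity. No curve in $\Xi_{\Phi,\Fb}$ has trivial monodromy.
\end{lem}
\begin{proof}
For $\Sh_K$, and likewise for $Y_\Phi$, the first assertion follows from \ref{arcs}. An unramified $\Fb((x))$-point of $\Xi$ therefore extends in $Y_\Phi$, and hence in $C_\Phi$. It is then of the form $\lambda(x)\xi(x)$, and $\lambda$ must vanish. A curve with trivial monodromy is thus complete. Over $\mathbb{C}$ it lifts to the universal cover of $\Xi$, which contains no compact curve.
\end{proof}

\subsection{}\label{forms}
An \textbf{ample automorphic line bundle} will mean an $H$-equivariant ample line bundle $L$ on the tower of minimal compactifications $\Sh_K^{\min}$, with the following extra structure. On each formal chart, $L$ is identified with the pull-back of its restriction along $Y_\Phi\to\Sh_K^{\min}$, compatibly with the maps between charts in Theorem \ref{pink}. Suitable powers of the logarithmic canonical bundle $\omega$ are examples \cite[\S3]{Mu}, \cite[Ch.~8]{Pi}. So is the Hodge bundle in the Hodge type case \cite[\S5.1]{MP}.

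A \textbf{form} of weight $k$ is a section of $L^k$ over some $\Sh^{\min}_{K}\otimes F^{\nr}$. It is a \textbf{cusp form} if it vanishes on the boundary. At $\Phi$, a form $f$ of level $K$ has a Fourier--Jacobi expansion $\sum_Tf_T$. The index $T$ runs over the elements of $\bB^\vee$ that are non-negative on $\bH$. The term $f_T$ is a section of $L^k$ over $\Xi$ that is \textbf{homogeneous of index $T$}, meaning that $f_T(a\xi)=a^Tf_T(\xi)$.

Expansions are multiplicative and $H_\Phi$-equivariant. For a cusp form, every index that occurs is positive on all rays of $\Sigma$ at $\Phi$. If a set of forms has no base point on $\tSh$, then their terms have none on $\tXi$, as one sees on the arcs $\lambda(x)\xi$.

\begin{lem}\label{isolate}
Let $f_T$ be a term of a form $f$, and fix $(\Phi,\sigma)$. Locally on the profinite set $\pi_0(\tXi_{F^{\nr}})$, there is an $\cO^{\nr}$-linear combination of $H$-translates of $f$ with expansion
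\[
f_T+\sum_{T'}f_{T+T'},
\]
where each $T'$ that occurs lies in $\sigma^\vee$ and is positive on $\sigma\cap\bH$.
\end{lem}
We say that such a form \textbf{isolates} $f_T$.
\begin{proof}
Let $\bB$ be the lattice at the level of $f$, and let $N$ be a power of $\ell$. By \ref{hecke}(2), we can average the translates of $f$ by $N^{-1}\bB/\bB$ against a character. Locally this keeps exactly the terms of index $T+T'$ with $T'\in N\bB^\vee$.

If $e\in\bB$ generates a ray of $\sigma$, then $\langle T',e\rangle$ is a multiple of $N$ and is at least $-\langle T,e\rangle$. So $T'\in\sigma^\vee$ once $N$ is large. Next, choose an interior point $\lambda$ in each face of $\sigma$ that meets $\bH$. Only finitely many indices $T+T'$ have $\langle T',\lambda\rangle=0$, and a large $N$ excludes those with $T'\neq0$.
\end{proof}

\section{The $p$-adic structure at the boundary}

Choose a projective model of $\Sh_K^{\min}$ with an extension $\cL_0$ of $L$. This gives norms $|\cdot|$ on the fibers of $L^k$, and a supremum norm $\|\cdot\|$ on forms of all levels. In each weight, another choice gives equivalent norms.

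\begin{prp}\label{bounded}
\mbox{}
\begin{enumerate}
\item If $L$ is a power of $\omega$, then every form has bounded $H$-orbit.
\item If $L$ polarizes an $S$-model, then the forms in $H^0(\tS_{\cO^{\nr}},\cL^k)$ are a bounded set. In particular, every form has bounded $H$-orbit.
\end{enumerate}
\end{prp}
\begin{proof}
By \cite[6.5]{dJ}, the chosen model has a projective strictly semi-stable alteration $\cT$ over some $\cO'$. By normality, it is enough to bound a form at the valuations lying over the components $D_i$ of the special fiber of $\cT$.

(1) We use the integrality of logarithmic derivatives, as in \cite{Te}. Let $f$ be a section of $\omega^k$ of level $K'$. Cover a proper model of a smooth toroidal compactification of $\Sh_{K'}$ by finitely many affines $\Spec B$. On each of them, $f$ is a $B[1/p]$-linear combination of products of forms $d\log a_1\wedge\dots\wedge d\log a_d$, with the $a_i$ non-zero rational functions.

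Let $R$ be the local ring at a generic point of the special fiber of a smooth scheme of relative dimension $d$ over the integers of a finite extension of $F$. Every non-zero $a\in R[1/p]$ is a constant times a unit, so $d\log a\in\Omega^1_R$. Hence there is an integer $c$, independent of $R$, such that $p^cf$ pulls back into $(\Omega^d_R)^k$ under every dominant map $\Spec R[1/p]\to\Sh_{K'}$.

By Abhyankar's lemma, each finite layer of $\tSh$ becomes \'etale over the generic points of the $D_i$ after an extension of $\cO'$. So $p^c\,hf$ is integral in $(\Omega^d_{\cT/\cO'})^k$ over these points, for every $h\in H$. At each of these finitely many points, this lattice is commensurable with $\cL_0^k$.

(2) The coefficients of the characteristic polynomial of such a form over $\Sh_K$ are forms of level $K$ that are integral on $\cS_K$. So it suffices to find a constant $c$ with $\|f\|\le c^j$ for every form $f\in H^0(\cS_{K,\cO^{\nr}},\cL^j)$. This is an estimate of Izumi type; cf.~\cite[\S6]{BFJ}.

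Work on a connected component of $\cT$, with an ample class $\mathcal{A}$. Let $n_i$ be the order of $f$ along $D_i$, as a section of $\cL_0^j$. The horizontal part of the divisor of $f$ is effective. So for each $a$,
\[
\sum_{i\ne a}(n_i-n_a)\,(D_i\cdot D_a\cdot\mathcal{A}^{d-1})\le j\,(\cL_0\cdot D_a\cdot\mathcal{A}^{d-1}).
\]
Start from the smallest $n_a$ and use the connectedness of the special fiber. This gives $\max n_i-\min n_i=O(j)$.

Special points are good, by the reciprocity law, so each component of $\cS_K$ has non-empty special fiber. We may therefore choose the model so that some $D_i$ lies over a component of that fiber. This $n_i$ is at least $-O(j)$, and then so are all the others.
\end{proof}

\emph{From now on, $L$ is as in one of the two cases of the proposition.} An element of $H_\Phi$ that fixes $y\in\widetilde Y_\Phi(\Fb)$ then acts on the line $L_y$ by a unit. Indeed, a form that does not vanish at $y$ has bounded orbit. This applies to $t$ and to the elements of $U_\Phi$.

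\subsection{}\label{trop}
We next describe the good points of $\Xi$. They lie over good points of $Y_\Phi$. A Levi subgroup of $Q$ gives a finite \'etale Galois cover $Y^\flat\to Y_\Phi$ and a $Y_\Phi$-morphism $\epsilon:Y^\flat\to\Xi$. This morphism sends points lying over good points of $Y_\Phi$ to good points.

Let $y\in Y_\Phi(F')$ be good, and enlarge $F'$ so that a point $\xi_y$ in the image of $\epsilon$ lies over it. The fiber $C_y$ is an abelian variety with unramified $\ell$-adic Tate module, so it has good reduction. Extend $\Xi_y$ to an $\bE$-torsor $\cX_y$ over the abelian scheme, in such a way that $\xi_y$ is integral. The special fiber of $\cX_y$ is smooth and irreducible. By Abhyankar's lemma, the inertia along it equals the inertia of $\xi_y$, which is trivial. So the tower is \'etale over $\cX_y$, and all integral points of $\cX_y$ are good.

Every point $\xi$ of $\Xi$ or of $\tXi$ over $y$ can thus be written as $a\xi_0$, with $\xi_0$ good and $a$ in the torus. Put
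\[
\trop(\xi)=\operatorname{ord}_p(a)\in\bB\otimes\Q .
\]
By Kummer theory, the inertia group of $\xi$ is open in $\Q_S\cdot\trop(\xi)\subset W_\Phi$. So $\trop(\xi)$ is well defined, and it vanishes exactly when $\xi$ is good. We set
\[
\cD_\Phi=\{\xi\in\tXi(\Fb):\ \xi\text{ lies over a good point of }Y_\Phi,\ \trop(\xi)\in\bH\}.
\]
This set is stable under $H_\Phi$.

\begin{thm}\label{denominators}
For each $k$ there is a constant $c_k$ such that
\[
|f_T(\xi)|\le c_k\sup_{h\in H}\|hf\|
\]
for all forms $f$ of weight $k$, all indices $T$, and all good $\xi\in\tXi(\Fb)$.
\end{thm}
\begin{proof}
Choose a smooth $\Sigma$ that has a ray in $\bH$, with primitive generator $\lambda$. The corresponding stratum $Z$ has codimension one, and $\Xi$ is the complement of the zero section in its normal bundle. Cover $Z$ by finitely many affine opens of $\Sh_K^\Sigma$ on which $L$ is trivial and there are \'etale coordinates $x_1,\dots,x_d$, with the boundary equal to $Z=\{x_1=0\}$.

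The set of good points of $\Xi$ is bounded. So it is a finite union of sets, each bounded in the part of $\Xi$ lying over one of these opens. On a bounded set, the inverse function theorem holds with a uniform radius. Letting $x_1$ vary, we find a power $c$ of $p$ with the following property. For each good $\xi$ there is a map $\alpha$ from the closed unit disc to $\Sh_K^\Sigma$, meeting the boundary only at $x=0$, with leading term $\lambda(c)\xi$. Moreover, the chosen generators of $L$ have norms bounded above and below on all these discs.

Suppose that $f'$ isolates $f_T$ near $\xi$, with respect to our ray. Apply Abhyankar's lemma to the divisor $\varpi x=0$ in $\Spec\cO'[[x]]$. It shows that $\alpha^*f'$ is a power series in a root of $x$, with bounded coefficients. Its leading coefficient has norm $|c|^{\langle T,\lambda\rangle}|f_T(\xi)|$. Cauchy's inequality gives
\[
|c|^{\langle T,\lambda\rangle}|f_T(\xi)|\le c_k\|f'\|\le c_k\sup_h\|hf\|,
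\]
where neither $c$ nor $c_k$ depends on the level of $f$.

Now apply this inequality to the form $t^{-j}f$ and the good point $\xi t^j$. The supremum is unchanged, and so is $|f_T(\xi)|$, but the index $T$ becomes $T/n^{2j}$. Let $j\to\infty$.
\end{proof}

\subsection{}\label{u}
For $\xi=a\xi_0\in\cD_\Phi$ we have $|f_T(\xi)|=p^{-\langle T,\trop\xi\rangle}|f_T(\xi_0)|$. So $\sum_Tf_T(\xi)$ converges, in a finite extension of $F$, for every form $f$. This defines a homomorphism on the graded ring of forms.

Some cusp form has a term with $f_T(\xi)\ne0$. The forms constructed in Lemma \ref{isolate} have values tending to $f_T(\xi)$ as $N\to\infty$. So the homomorphism does not kill all cusp forms, and it defines a point of $\tSh$. We obtain a map
\[
u_\Phi:\cD_\Phi\to\tSh(\Fb).
\]
It commutes with $H_\Phi$ and with the Galois action, so its image consists of bad points. Replacing $g$ by $gh$, for $h\in H$, replaces $u_\Phi$ by $u_\Phi\cdot h$. An equivalence $(\gamma,q,k)$ carries $u_\Phi\cdot k_S^{-1}$ to $u_{\Phi'}$.

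Suppose that $\Sigma$ is smooth, and call $z\in Z(\Phi,\sigma)(\Fb)$ \textbf{good} if it is the image of a good point of $\Xi$. Then \emph{at level $K$, the map $u_\Phi$ extends to an isomorphism between analytic neighborhoods of $z$ in $\Xi(\sigma)$ and in $\Sh_K^\Sigma$.}

Indeed, the good locus is open, so near $z$ the map $\Xi\to Z(\Phi,\sigma)$ has a section consisting of good points. Hence the points of $\Xi$ near $z$ have $\trop\in\sigma^\circ$, and all expansions converge uniformly near $z$. The formal isomorphism of Theorem \ref{pink} therefore converges at $z$, and the inverse function theorem applies.

\begin{thm}\label{unif}
\mbox{}
\begin{enumerate}
\item Every bad point of $\tSh(\Fb)$ lies in $u_\Phi(\cD_\Phi)$ for some cusp $\Phi$.
\item If $u_\Phi(\xi)$ and $u_{\Phi'}(\xi')$ have the same image in $\Sh_K$, then some equivalence of level $K$ from $\Phi$ to $\Phi'$ carries $\xi$ to $\xi'$.
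\end{enumerate}
\end{thm}
\begin{proof}
Fix a smooth $\Sigma$.

(1) Let $y$ be a bad point, with Galois representation $\rho:\operatorname{Gal}(\Fb/F')\to K_S$. By the monodromy theorem, we may assume that the image of inertia is generated by $\exp(\nu)$, with $\nu\ne0$ nilpotent. The image of $\rho$ preserves the monodromy filtration of $\nu$.

The Jacobson--Morozov cocharacters of the components of $\nu$ therefore give an element $b\in H$ with two properties: $b^{-j}\nu b^j\to0$, and the homomorphisms $b^{-j}\rho b^j$, for $j\geq0$, are equicontinuous. After enlarging $F'$, these homomorphisms all take values in $K_S$. The images $y_j\in\Sh_K$ of the points $yb^j$ are then rational over $F'$. A subsequence converges to some $z\in\Sh_K^\Sigma(F')$.

Take a small polydisc around $z$, with boundary $x_1\cdots x_r=0$. Apply Abhyankar's lemma to the divisor $\varpi x_1\cdots x_r=0$ in $\Spec\cO'[[x_1,\dots,x_d]]$. We get commuting elements $\gamma_0,\dots,\gamma_r\in K_S$ such that, up to conjugacy, $y_j$ has the inertia generator
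\[
\gamma_0\prod_{i=1}^r\gamma_i^{\operatorname{ord}_\varpi x_i(y_j)}.
\]
These generators are non-trivial and tend to $1$. So $r>0$, and $\gamma_0$ lies in the closed subgroup generated by $\gamma_1,\dots,\gamma_r$.

Say $z\in Z(\Phi,\sigma)$. By \ref{arcs}, this subgroup lies in the $\Q_S$-span of $\sigma\cap\bB$ in $W_\Phi$. Also, $\gamma_0$ generates the inertia of the leading term $\xi$ of the arc $x_1=\dots=x_r=x$, $x_{r+1}=\dots=x_d=0$. Thus $\xi$ lies over a good point of $Y_\Phi$, and $\trop(\xi)$ is in the span of $\sigma$. Translating $\xi$ by the subtorus attached to $\sigma$, we see that $z$ is good.

By \ref{u}, $y_j$ is in the image of $\cD_\Phi$ for large $j$. The union of the sets $u_\Phi(\cD_\Phi)$ is $H$-stable, so it contains $y$.

(2) Changing $\Phi'$ by an element of $K_S$, we may assume that $u_\Phi(\xi)=u_{\Phi'}(\xi')=y$. The Lie algebra of the inertia group of $y$ is spanned both by $\trop(\xi)$ and by $\trop(\xi')$. By \ref{hecke}(5), a single element $t\in H_\Phi\cap H_{\Phi'}$ has the properties in \ref{hecke}(4) for both cusps.

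As in (1), the images at level $K$ of all $\xi t^j$ and $\xi't^j$, for $j\ge0$, are rational over one field $F'$. Let $\trop(\xi)\in\sigma^\circ$. After enlarging $F'$, we can write $\xi t^j=\lambda(\varpi)^{n^{2j}}\xi_j$ at level $K$, with $\lambda\in\sigma^\circ$ and $\xi_j\in\Xi(F')$ good. By compactness, a subsequence of the $\xi t^j$ converges to a good point $z\in Z(\Phi,\sigma)$. Along a further subsequence, $\xi't^j$ converges to a good point $z'\in Z(\Phi',\sigma')$.

Both $z$ and $z'$ are the limit of $yt^j$ in $\Sh_K^\Sigma$. So some equivalence $(\gamma,q,k)$ carries $(\Phi,\sigma,z)$ to $(\Phi',\sigma',z')$. By the local injectivity in \ref{u}, for some large $j$ it carries $\xi t^j$ to $\xi't^j$ at level $K$. Adjusting $q$ and $k$, we may assume that it does so at infinite level. Then $yt^j=yt^jk_S^{-1}$, so $k_S=1$. The equivalence therefore commutes with $H_\Phi$, and it carries $\xi$ to $\xi'$.
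\end{proof}

This proves Theorem \ref{C}; an arbitrary neat level is handled by taking a finite quotient.

\section{Existence of polarized models}

In this section $L$ is a power of $\omega$. Call an $\cO$-module $M$ of $F$-rational cusp forms of a fixed weight \textbf{admissible} if it is bounded and $H$-stable, and finitely many of its elements define a quasi-finite morphism from some $\Sh_{K'}$ to a projective space. Such modules exist by Proposition \ref{bounded}(1). For a set of forms $N$, write $|N|(y)=\sup_{f\in N}|f(y)|$.

\begin{prp}\label{SM}
Each admissible $M$ determines a limit $\tS(M)$ of models of the varieties $\Sh_{K'}$, with finite transition maps and an action of $H$. It satisfies (M2) and (M3), with $\cL$ generated by $M$.
\end{prp}
\begin{proof}
Take $\cW$ and a finite set $M_0\subset M$ as in Lemma \ref{finite}. We claim that there is a finite set $M_1$, with $M_0\subset M_1\subset M$, such that
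\begin{equation}\label{sep}
|M_0|(y)<|M_1|(y)\qquad\text{for all bad }y\in\tSh(\Fb).
\end{equation}

Work at a level $K_0$ that fixes the elements of $M_0$. Since $M_1$ can be made $K_0$-stable, Theorem \ref{unif}(1) reduces us to finitely many pairs $(\Phi,\sigma)$, and to the points $y=u_\Phi(a\xi_0)$ with $\xi_0$ good and $\lambda=\operatorname{ord}_p(a)\in\sigma^\circ$.

Let $\mu(\xi_0)$ be the supremum of $|f_T(\xi_0)|$ over all $f\in M$ and all $T$. By Theorem \ref{denominators} and Lemma \ref{finite}, finitely many terms compute $\mu$ at all good points. Their translates by $t^{-j}$ do so as well. We may thus assume that their indices satisfy $\langle T,e\rangle<1$ for the primitive generator $e$ of each ray of $\sigma$.

Isolate these terms; finitely many forms suffice. For each $y$ as above, one of these forms has an expansion whose value at $a\xi_0$ has norm $\mu(\xi_0)p^{-\langle T,\lambda\rangle}$, with such an index $T$. On the other hand, all indices $T'$ occurring in $M_0$ have $\langle T',e\rangle\ge1$. So the elements of $M_0$ have strictly smaller values. We take $M_1$ to contain the translates out of which the isolating forms are built. This proves \eqref{sep}.

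Let $K'$ be a normal subgroup of $K$ fixing the elements of $M_1$, and let $\cW'$ be the corresponding cover of $\cW$. The set $M_1$ defines a morphism $\cW'\to\PP^n_\cO$, which we may assume to be quasi-finite on $\Sh_{K'}$. Extend it to a compactification of $\cW'$. By \eqref{sep} and \ref{lifting}, a point in the special fiber of the compactification lies in $\cW'$ exactly when some coordinate from $M_0$ is non-zero there. So the fibers of $\cW'\to\PP^n_\cO$ are proper. Lemma \ref{contract} gives a model $\cS_{K'}$, open in a projective scheme $\overline\cS$.

For $f\in M_0$, the non-vanishing loci of $f$ in $\cS_{K'}$ and in $\overline\cS$ have the same special fiber. The second locus is affine. The generic fiber of the first is affine, because $f$ is a cusp form. So the inclusion of the first in the second is an affine morphism, and the first is affine.

Define the models at other levels by normalization and finite quotients. The lattice in $L^k$ at a good point is the one generated by $M$, so $H$ acts by Lemma \ref{rigid}. Property (M2) follows from Proposition \ref{W}(2).
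\end{proof}

\subsection{}\label{choice}
Assume the hypothesis of Theorem \ref{A}. For $\ell\in S$, consider the almost simple factors of the simply connected cover of $G^{\mathrm{der}}_{\Q_\ell}$. Let $H_1,\dots,H_m\subset H$ be the images of their groups of $\Q_\ell$-points. The factors are isotropic. So each $H_i$ is perfect, and its proper normal subgroups are central \cite[\S7.2]{PlR}.

Choose a normal subgroup $K'\subset K$ that contains none of the groups $K\cap H_i$. Let $M^{(0)}$ be the $\cO[H]$-module generated by finitely many cusp forms that embed $\Sh_{K'}$ in projective space. Let $M^{(i)}$ be the span of the forms $(h-1)f$, with $h\in H_i$ and $f\in M^{(0)}$. Since $K/K'$ acts freely on $\Sh_{K'}$, the module $M^{(i)}$ has no base point on $\tSh$. Since $H_i$ is perfect, $M^{(i)}$ has no $H_i$-coinvariants.

The product $M=M^{(0)}M^{(1)}\cdots M^{(m)}$ is admissible. On $\tS=\tS(M)$, each factor generates an invertible sheaf, because their product does. If $H_i$ fixed a geometric point of $\tS$, it would act trivially on the fiber there of the sheaf generated by $M^{(i)}$. That is impossible. So \emph{no $H_i$ has a fixed point on $\tS$.}

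\begin{proof}[Proof of Theorem \ref{A}]
We must show that a small $K_S$ acts on $\tS$ with trivial inertia groups. Suppose not, and let $\widetilde Z\subset\tS$ be the preimage of the closure of the set of points of $\cS_K$ with non-trivial inertia. Non-trivial inertia groups are infinite, so $\widetilde Z$ does not depend on $K_S$ and is $H$-stable. It lies in the special fiber.

\emph{Step 1: the generic points of $\widetilde Z$ have non-trivial inertia.} The map $\cW\to\cS_K$ is proper and birational. By proper base change, the inertia group at a geometric point is the monodromy group of $\widetilde\cW$ on the fiber of $\cW$.

Restrict $\cW$ to an irreducible closed subset of $\cS_K$. After a dominant quasi-finite base change and passage to reduced schemes, it becomes flat with geometrically reduced fibers. For such a family, specialization of fundamental groups is surjective \cite[X 2.4]{SGA1}. So if inertia is trivial at the generic point of the subset, it is trivial on a dense open part. The assertion follows.

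\emph{Step 2: blowing up.} By (M3), finitely many cusp forms in some $H^0(\tS,\cL^j)$ have common zero locus $\widetilde Z$. Let $M'$ be the $\cO[H]$-module they generate, and put $\tS'=\tS(MM')$. Both $M$ and $M'$ generate invertible sheaves on $\tS'$. Lemma \ref{rigid} gives an $H$-equivariant map $\tS'\to\tS$, which is proper and birational at finite levels. The preimage of $\widetilde Z$ is a divisor.

Let $\Omega$ be the profinite set of generic points of the special fiber of $\tS'$. It has finitely many $K_S$-orbits. Every generic point of $\widetilde Z$ is the image of a point of $\Omega$.

\emph{Step 3: $\Omega$ carries a finite $H$-invariant measure of full support.} Let $N\subset MM'$ be a finitely generated submodule, large enough to define a quasi-finite morphism from $\cS'_{K'}$ to $\PP(N)$ whenever $K'$ fixes $N$ pointwise. Let $\Omega'\subset\Omega$ be open and closed. Choose such a $K'$ that also preserves $\Omega'$, and put
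\[
\mu_N(\Omega')=\operatorname{vol}(K'_S)\sum_{D\in\Omega'/K'_S}m_D\deg_N(D).
\]
Here $m_D$ is the multiplicity of the component $D$ in the special fiber of $\cS'_{K'}$, and $\deg_N(D)>0$ is the degree of its image cycle in $\PP(N)$.

By the projection formula, this number does not depend on $K'$. It increases with $N$, since linear projection does not increase degrees. It is at most $\operatorname{vol}(K'_S)$ times the degree of the image cycle of the generic fiber. If $k$ is the weight of $MM'$, this is at most $\operatorname{vol}(K'_S)\deg_{L^k}(\Sh^{\min}_{K'})$, which does not depend on $K'$. So $\mu=\sup_N\mu_N$ is a finite measure of full support. The group $H$ is unimodular and permutes the modules $N$, so it preserves $\mu$.

\emph{Step 4: conclusion.} Send a point of $\Omega$ to the Lie algebra $\mathfrak{i}=\bigoplus_\ell\mathfrak{i}_\ell$ of the inertia group at its image in $\tS$. This map is $H$-equivariant, and hence continuous.

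Let $\chi$ be a cocharacter of $G_{\Q_\ell}$. Every forward orbit of $\chi(\ell)$ on a Grassmannian of $\Lie G_{\Q_\ell}$ converges to a fixed point, as one sees in Pl\"ucker coordinates. By Poincar\'e recurrence and Step 3, $\chi(\ell)$ fixes all the $\mathfrak{i}$. The elements $\chi(\ell)$ generate a normal subgroup of $H$ containing every $H_i$. So each $\mathfrak{i}$ is an ideal.

By the reciprocity law, the tower attached to the torus $G/G^{\mathrm{der}}$ is unramified over its small levels. So $\mathfrak{i}$ lies in the derived algebra.

Now let $z$ be a generic point of $\widetilde Z$. By Step 1, its inertia group contains an open subgroup of some $H_i$. The orbit $zH$ is a finite union of $K_S$-orbits, so one open subgroup of $H_i$ lies in the inertia groups of all its points. The subgroup of $H$ that fixes all geometric points over $zH$ is normal. It therefore contains $H_i$, which contradicts \ref{choice}.
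\end{proof}

\section{Compactifications and their stratifications}

Fix a polarized $S$-model. Here is the precise form of Theorem \ref{B}.

\begin{thm}\label{main}
Let $K$ be neat and let $\Sigma$ be smooth. There is a normal algebraic space $\cS_K^\Sigma$, proper and flat over $\cO$, with generic fiber $\Sh_K^\Sigma$, that contains $\cS_K$ as an open subspace. For each cusp there is a model $\cX_\Phi\to\cC_\Phi\to\cY_\Phi$ of $\Xi_\Phi\to C_\Phi\to Y_\Phi$. They have the following properties.
\begin{enumerate}
\item The map $\cC_\Phi\to\cY_\Phi$ is proper. The torus $\bE$ acts on $\cX_\Phi$ with finite stabilizers, and
\[
\cX_\Phi=\underline{\Spec}_{\cC_\Phi}\bigoplus_{T\in\bB^\vee}\Psi_T,\qquad\Psi_0=\cO_{\cC_\Phi}.
\]
Define $\cX_\Phi(\sigma)$, and its closed stratum $\cZ(\Phi,\sigma)$, by restricting this sum to $T\in\sigma^\vee$ and to $T\in\sigma^\perp$, respectively.
\item The boundary of $\cS_K^\Sigma$ is the support of a relative effective Cartier divisor. It is stratified by the $\cZ(\Phi,\sigma)$, with the same index set and closure relations as in characteristic $0$.
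\item The completions of $\cS_K^\Sigma$ and of $\cX_\Phi(\sigma)$ along $\cZ(\Phi,\sigma)$ are isomorphic, by an extension of the isomorphism in Theorem \ref{pink}.
\item The morphisms $\Sh_{K'}^{\Sigma'}\to\Sh_K^\Sigma$ induced by elements of $H$ extend to these models.
\item If $\cS_K$ is smooth, then each $\cX_\Phi\to\cC_\Phi$ is an $\bE$-torsor. In general, $K$ contains a level $K'$ such that this holds for the normalization of $\cS_K$ in $\Sh_{K'}$. Whenever it holds, every geometric point of the compactification shares an \'etale neighborhood with a point of the interior.
\end{enumerate}
\end{thm}

The proof occupies the rest of the paper. We assume that $K$ is small until \ref{descent}.

\subsection{}\label{ring}
Let $M_k$ be the set of cusp forms $f\in H^0(\tS_{\cO^{\nr}},\cL^k)$ whose non-vanishing locus $\tS_f$ is affine. It is an $H$-stable module. Indeed, $\tS_{f+f'}$ is covered by the affine opens where $f/(f+f')$ and $f'/(f+f')$ are invertible, and these two functions sum to $1$.

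The module $M_k$ is bounded by Proposition \ref{bounded}(2), and $M_1$ generates $\cL$. For $f\in M_k$, every function on $\tS_f$ has the form $f'/f^j$ with $f'\in M_{jk}$.

Fix a cusp. Let $A=\bigoplus_kA_k$ be the $\cO^{\nr}$-algebra generated by the idempotents of $\tXi_{F^{\nr}}$ and the terms $f_T$ of all $f\in M_k$, for $k>0$. \emph{Locally on $\pi_0(\tXi_{F^{\nr}})$, each homogeneous element of $A_k$ with $k>0$ is a term of a form in $M_k$.} For a product of terms, one sees this by isolating the factors and multiplying. The ring $A$ is Galois-stable, so the constructions below descend to $\cO$.

\begin{lem}\label{gauss}
For good $\xi\in\tXi(\Fb)$, put $\mu_k(\xi)=\sup\{|f_T(\xi)|:f\in M_k,\ T\}$. Then $\mu_k=\mu_1^k$, and $\mu_1(\xi)$ depends only on the image of $\xi$ in $Y_\Phi$.
\end{lem}
\begin{proof}
At every level $K'$, the point $\xi$ is rational over an unramified extension of one fixed field $F'$. Let $\cO'_{K'}$ be its ring of integers, and let $\sigma$ be a cone of maximal dimension. By Theorem \ref{denominators}, expansion at $\xi$ maps the $F$-rational forms of level $K'$ into $\cO'_{K'}[[\sigma^\vee\cap\bB_{K'}^\vee]][1/p]$.

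Localize the rings $\cO'_{K'}[[\sigma^\vee\cap\bB_{K'}^\vee]]$ at $\varpi$, and take their union. This is a discrete valuation ring $R$, and we have a point of $\tSh(R[1/p])$ at which $f$ has norm $\max_T|f_T(\xi)|$. By (M2), this point extends to $R$. Hence
\begin{equation}\label{mu}
\mu_k(\xi)=\max_T|f_T(\xi)|^k
\end{equation}
for any $f\in M_1$ that generates $\cL$ over $R$. This proves the first assertion.

Now let $y\in Y_\Phi(F')$ be good. The tower is \'etale over the scheme $\cX_y$ of \ref{trop}. So, as in Lemma \ref{finite}, $A_1$ generates a coherent fractional ideal on $\cX_y$, trivial on the generic fiber. Scale it so that it is integral and not divisible by $\varpi$. Its zero locus is then a proper closed subset of the special fiber.

The function $\mu_1$ is invariant under $\bE(\Ob)$ and under $U_\Phi$. By \ref{hecke}(3), the zero locus is the preimage of a closed subset of an abelian variety that is stable under all $\ell$-power torsion translations. So it is empty, and $\mu_1$ is constant on the good points over $y$.
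\end{proof}

\begin{lem}\label{free}
The group $\Gamma=K_S\cap H_\Phi$ acts freely on the geometric points of $\Proj A$.
\end{lem}
\begin{proof}
Suppose that $\gamma\ne1$ fixes a point $z$. Choose $f\in M_k$ and $T$ with $f_T(z)\neq0$, such that $f$ isolates $f_T$ near $z$ for a cone of maximal dimension. Replacing $\gamma$ by a power, we may assume that it fixes $f$.

By (M1), $\gamma$ has no fixed point on the affine scheme $\tS_f$. So the functions $\gamma b-b$ generate the unit ideal. After clearing denominators, this reads
\[
f^{2j}=\sum_ia_i(\gamma b_i-b_i),\qquad a_i,b_i\in M_{jk}.
\]
Take the terms of index $2jT$. On the left we get $f_T^{2j}$. On the right we get a finite sum of multiples of elements $\gamma\psi-\psi$, with $\psi\in A_{jk}$. These elements vanish at $z$, because $\gamma$ fixes $z$ and $f_T$. This is a contradiction.
\end{proof}

\begin{prp}\label{X}
There is a model $\cX$ of $\Xi$ whose integral points are the good points, and over which the tower extends to a $\Gamma$-torsor $\widetilde\cX$. It carries an ample extension $\cL_\Phi$ of $L$, such that $A_k\subset H^0(\widetilde\cX_{\cO^{\nr}},\cL_\Phi^k)$ for all $k$. Finitely many $\Gamma$-invariant homogeneous elements of some $A_k$ generate $\cL_\Phi^k$ and define a quasi-finite map on $\cX$. Moreover, assertion (1) of Theorem \ref{main} holds.
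\end{prp}
\begin{proof}
Apply Lemma \ref{finite} to $\Xi$ and $A_1$. By Lemma \ref{gauss}, the elements of $A_k$ are sections of the $k$-th power of the resulting line bundle. So we get a $\Gamma$-equivariant map from $\widetilde\cW_{\cO^{\nr}}$ to $\Proj A$.

The ring $A$ is integral over $A^\Gamma$. Hence finitely many homogeneous elements of $A^\Gamma$, of a common weight $k$, define a morphism $\cW\to\PP^n$. Choose them so that the closed subset $\cW\times_{\PP^n}\cW$ of $\cW\times\cW$ is as small as possible. Then each geometric fiber maps to a single point of $\Proj A^\Gamma$. Each connected component of its preimage in $\widetilde\cW$ therefore maps to a single point of $\Proj A$. By Lemma \ref{free}, the tower has trivial monodromy on the fibers.

It follows from Proposition \ref{W}(2) that the fibers are proper, and from Lemma \ref{infinity} that $\Xi\to\PP^n_F$ is quasi-finite. Lemma \ref{contract} now gives $\cX$, open in a projective scheme $\overline\cX$. Let $\widetilde\cX$ be its normalization in $\tXi$. By normality, $A_1$ generates an invertible sheaf $\cL_\Phi$ on $\widetilde\cX$, whose $k$-th power is $\cO(1)$, and all elements of $A$ are integral. So $\widetilde\cX$ maps to $\Proj A$, and $\Gamma$ acts freely on it. In particular, $\cL_\Phi$ descends to $\cX$.

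The torus acts on $\PP^n$, hence on $\overline\cX$. It preserves $\cX$, since $\bE(\Ob)$ preserves the good points. Along the orbit map of an integral point, the tower is induced from the Kummer tower of $\bE$. In the special fiber this is non-trivial on every one-parameter subgroup, so all stabilizers are finite.

As $\cL_\Phi^k$ is ample and linearized, $\cX$ is covered by invariant affine opens. Their rings of invariants glue to a quotient $\cC$. Locally on $\cC$, there are homogeneous units whose indices form a subgroup of finite index in $\bB^\vee$. In particular, $\Ob$-points of $\cC$ lift to $\cX$. By \ref{trop}, they correspond bijectively to the points of $C_\Phi$ lying over good points of $Y_\Phi$. Applying \ref{lifting} to the diagonal, we see that $\cC$ is separated.

Finally, let $\cY^\flat$ be the normalization of $\cX$ in the finite map $\epsilon:Y^\flat\to\Xi$. By Lemma \ref{gauss}, the lattice defined by $\cL_\Phi$ at a good point depends only on the image of the point in $Y_\Phi$. So Lemma \ref{rigid} extends the Galois action from $Y^\flat$ to $\cY^\flat$. Let $\cY$ be the quotient. A power of $\cL_\Phi$ descends to an ample line bundle on it, and the same lemma gives a map $\cX\to\cY$. This map factors through $\cC$, and $\cC\to\cY$ is proper by \ref{lifting}.
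\end{proof}

\subsection{}\label{coordinates}
A \textbf{boundary point} will mean a closed point $s$ in the special fiber of some $\cZ(\Phi,\sigma)$. Let $\widehat R_s$ be the complete local ring of $\cX(\sigma)$ at $s$. It is a normal domain of dimension $d+1$. A point of $\Xi(\Fb)$ specializes into $\cZ(\Phi,\sigma)$ exactly when it is the image of some $\xi\in\cD_\Phi$ with $\trop(\xi)\in\sigma^\circ$.

Let $e_1,\dots,e_r$ generate the rays of $\sigma$, and let $I$ be the ideal of $\cZ(\Phi,\sigma)$. Forms $f_0,\dots,f_m\in M_k$ of level $K$ are \textbf{coordinates at $s$} if the following hold on the $I$-adic completion of $\cX(\sigma)$, over a neighborhood of the image of $s$ in $\cC$. We put $h_i=f_i/f_0$.
\begin{enumerate}
\item $f_0\in\psi_0(1+I)$, where $\psi_0$ is a homogeneous generator of $\cL^k_\Phi$.
\item For $1\le i\le r$, we have $h_i\in b_i(1+I)$. Here $b_i$ is a homogeneous unit on $\cX$, whose index is positive on $e_i$ and zero on the other $e_j$.
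\item The remaining $h_i$ are regular, and they define a quasi-finite map on $\cZ(\Phi,\sigma)$.
\end{enumerate}

\begin{lem}\label{exist}
After replacing $K_S$ by an open normal subgroup, and $\cO$ by a finite unramified extension, there are coordinates at every boundary point.
\end{lem}
\begin{proof}
Fix $s$. Proposition \ref{X} gives ratios of homogeneous elements of $A$ that define a quasi-finite map near the orbit in $\cX$ corresponding to $s$. Those that do not vanish on the orbit have indices spanning $\bB^\vee\otimes\Q$.

Taking powers and products of these ratios, we obtain units $b_1,\dots,b_r$ as in (2). We also obtain functions $b_{r+1},\dots,b_m$, with indices in $\sigma^\perp$, that define a quasi-finite map on the closed stratum. Write $b_i=\psi_i/\psi_0$ with a common denominator $\psi_0$ that does not vanish on the orbit. By \ref{ring} and Lemma \ref{isolate}, there are forms $f_i\in M_k$ isolating the $\psi_i$ near a chosen point over $s$. They are coordinates at that point, at some deeper level.

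The existence of coordinates is an open condition. It persists at deeper levels, and it is invariant under $K$ and under the Galois group. We conclude by quasi-compactness.
\end{proof}

We make this replacement until \ref{descent}. The decomposition $\Sigma$ remains simplicial. Let $R_s$ be the ring of those rational functions, on the relevant component of $\Sh_K$, whose expansions lie in $\widehat R_s$.

\begin{prp}\label{chart}
$R_s$ is the local ring of a normal affine flat $\cO$-scheme $\cV$ of finite type at a closed point, and its completion is $\widehat R_s$. Put $\cV^\circ=\{h_1\cdots h_r\ne0\}$. We can choose $\cV$ so that:
\begin{enumerate}
\item $\cV$, with the divisors $h_i=0$ for $i\le r$, is \'etale locally isomorphic to $\cX(\sigma)$, with the divisors $b_i=0$;
\item $\cV^\circ$ is an open subscheme of $\{f_0\neq0\}\subset\cS_K$;
\item $\cV_F$ is an open subscheme of $\Sh_K^\Sigma$, and it meets $\Sh_K$ in $\cV_F^\circ$.
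\end{enumerate}
\end{prp}
We call such a $\cV$ a \textbf{chart} at $s$.
\begin{proof}
Let $\cV$ be the normalization of $\Spec\cO[h_1,\dots,h_m]$ in the function field. Expansion gives a map $\Spec\widehat R_s\to\cV$. Let $R$ be the local ring at the image of the closed point. The ideal $(h_1,\dots,h_r)$ has radical $I$. So by \ref{coordinates}(3), the map $\widehat R\to\widehat R_s$ is finite. As $\widehat R$ is a normal domain of dimension at most $d+1$, the map is also injective.

On the $\Ob$-points of $\widehat R_s$ off the boundary, the map to $\cV$ is induced by $u_\Phi$. If two of these points have the same image in $\Sh_K$, they differ by a self-equivalence of $\Phi$, by Theorem \ref{unif}(2). This equivalence preserves $\sigma$, so the two points are equal by Theorem \ref{pink}. Thus $\widehat R\to\widehat R_s$ has degree one and is an isomorphism. By faithful flatness, $R=R_s$.

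Artin approximation \cite[2.1, 2.6]{Ar}, applied to this isomorphism and to the units $h_i/b_i$, gives (1) after shrinking $\cV$. We may also assume that every intersection of the divisors $h_i=0$, for $i\le r$, is irreducible.

The affine scheme $\{f_0\ne0\}\subset\cS_K$ has a ring of functions generated by finitely many $f/f_0^j$ with $f\in M_{jk}$. Their expansions lie in $\widehat R_s[1/h_1\cdots h_r]$. So after shrinking $\cV$ they are regular on $\cV^\circ$. Conversely, the $h_i$ are regular on $\{f_0\neq0\}$. This proves (2).

For (3), take a closed point $z\in Z(\Phi,\sigma)$ specializing to $s$. By Theorem \ref{pink}, the $h_i$ are regular at $z\in\Sh_K^\Sigma$, and the resulting map to $\cV$ is an isomorphism on complete local rings at $z$. So the birational map from $\cV_F$ to $\Sh_K^\Sigma$ is a local isomorphism at the generic point of every stratum.

We now use the extension criterion \cite[III.7.2]{AMRT}. A holomorphic map to $\Sh_K(\mathbb{C})$, defined on the complement of some coordinate hyperplanes in a polydisc, extends to $\Sh_K^\Sigma(\mathbb{C})$ if and only if the logarithms of its monodromies lie in one cone of $\Sigma$. Locally, $\cV(\mathbb{C})$ is a finite quotient of such a polydisc, and the condition is constant along connected strata. So our birational map is a morphism on all of $\cV_F$. It is a local isomorphism in codimension one, and its target is $\Q$-factorial. By van der Waerden's purity theorem it is an open immersion.
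\end{proof}

The next result shows that a chart is also correct along the strata that belong to the faces of $\sigma$, even when these come from other cusps.

\begin{prp}\label{faces}
Let $\cV$ be a chart, and let $y$ be a closed point of its special fiber outside $\cV^\circ$. Then $\cO_{\cV,y}=R_{s'}$ for some boundary point $s'$.
\end{prp}
\begin{proof}
Every closed point in the special fiber of $\cX(\sigma)$ is the center of an arc $\lambda(x)\xi$ over $\cO'[[x]]$, with $\xi\in\cX(\cO')$. By Proposition \ref{chart}(1), there is therefore a map
\[
\alpha:\Spec\cO'[[x]]\to\cV,
\]
centered at $y$, that sends the locus $x\neq0$ into $\cV^\circ$. Let $z\in\cV(F')$ be the point $x=0$. The same boundary divisors pass through $z$ and through $y$.

Say $z\in Z(\Phi',\sigma')\subset\Sh_K^\Sigma$. Let $\xi'\in\Xi_{\Phi'}(F')$ be the leading term of $\alpha$, with cocharacter $\lambda'$. By (M1), the tower is \'etale over $\cO'[[x]][1/x]$. By Abhyankar's lemma, it is split by roots of $x$ and unramified extensions. So $\xi'$ is good, by \ref{arcs}.

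Thus $\lambda'(x)\xi'$ is an $\cO'[[x]]$-point of $\cX_{\Phi'}(\sigma')$, centered at a boundary point $s'$. Let $\cV'$ be a chart at $s'$, with coordinates $f'_i\in M_{k'}$. We get an arc $\alpha'$ in $\cV'$, which passes through $z$ and has the same leading term as $\alpha$.

Consider the rational function $\phi=(f_0')^{k}/f_0^{k'}$. It is regular on $\cV^\circ$, and its inverse is regular on $\cV'^\circ$. So $\alpha^*\phi$ and $\alpha'^*\phi^{-1}$ lie in $\cO'[[x]][1/x]$. Near $z$, the divisor of $\phi$ is supported on the boundary. By \ref{arcs}, the leading coefficients of these two series are inverse to each other. Hence both series are units in $\cO'[[x]][1/x]$.

Multiply a power of $\phi$ by a monomial in $h_1,\dots,h_r$ so as to cancel its orders along the boundary. The result $\phi_1$ is regular on $\cV$ and non-zero at $z$. So $\alpha^*\phi_1$ is a unit in $\cO'[[x]]$, and $\phi_1$ is a unit at $y$. This shows that near $y$ the divisor of $\phi$ is supported on the boundary.

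It follows that the functions
\[
h_i'=\phi^{-1}\cdot f_i'(f_0')^{k-1}/f_0^{k'}
\]
have no poles on $\cV^\circ$ near $y$. They have none along the boundary divisors through $y$, because they are regular at $z$. By normality they are regular at $y$. So the birational map from $\cV$ to $\cV'$ is defined at $y$. It sends $y$ to $s'$, since both are specializations of $z$. By symmetry, its inverse is defined at $s'$.
\end{proof}

\subsection{}\label{glue}
We can now glue. Coordinates at $s$ are also coordinates at the nearby points of its stratum. So there are finitely many charts whose local rings include all the $R_s$. Add $\cS_K$ and $\Sh_K^\Sigma$ to this family.

Take two members of the family, and a closed point of the closure of the diagonal in their product. We claim that its two projections have the same local ring. This is clear in characteristic $0$. In characteristic $p$, both projections are specializations of one point $y\in\Sh_K(\Fb)$, by \ref{lifting}.

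By Proposition \ref{faces}, the points that specialize into the boundary of a chart are bad. So if $y$ is good, both local rings are that of $\cS_K$ at the specialization of $y$. If $y$ is bad, the local rings are $R_s$ and $R_{s'}$, for two boundary points. Then $y$ is the image of points $\xi\in\cD_\Phi$ and $\xi'\in\cD_{\Phi'}$, specializing to $s$ and $s'$. By Theorem \ref{unif}(2), an equivalence carries $\xi$ to $\xi'$. It respects expansions, so it extends to the models and carries $s$ to $s'$. Hence $R_s=R_{s'}$, and the claim follows.

The family therefore glues to a separated, normal, flat scheme $\cS_K^\Sigma$ of finite type, with generic fiber $\Sh^\Sigma_K$. Every good point of $\Sh_K$ is integral in it. So is every bad point, by Theorem \ref{unif}(1). Thus $\cS_K^\Sigma$ is proper, by \ref{lifting}.

The expansions of the coordinates define maps from the completion of $\cX_\Phi(\sigma)$ to $\cS_K^\Sigma$, near each boundary point. These maps agree with each other and with the map of Theorem \ref{pink}, since all are given by expansion. The resulting morphism is an isomorphism on complete local rings. It identifies the ideal of $\cZ(\Phi,\sigma)$ with that of the closure of $Z(\Phi,\sigma)$. So $\cZ(\Phi,\sigma)$ is separated, \'etale and birational over this closure, and hence open in it. Assertion (3) follows.

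By Proposition \ref{faces} and the argument for the claim, these strata partition the boundary. In a chart, the closure of a stratum is a union of intersections of the divisors $h_i=0$, and these intersections are flat over $\cO$. This gives assertion (2).

\subsection{}\label{descent}
Now let $K$ be any neat level. We have constructed $\cS^\Sigma_{K'}$ for a small normal subgroup $K'\subset K$, over a finite unramified extension $\cO'$. Its set of local rings is stable under the finite group $K/K'\times\operatorname{Gal}(\cO'/\cO)$, so this group acts on it. Let $\cS_K^\Sigma$ be the quotient algebraic space. Define $\cX_\Phi\to\cC_\Phi\to\cY_\Phi$ at level $K$ as the quotient by $K\cap H_\Phi$ of the corresponding schemes at level $K'$.

By the last statement of Theorem \ref{pink}, the stabilizer of the stratum $\cZ(\Phi,\sigma)$ in $K/K'$ is the image of $K\cap H_\Phi$. Taking invariants commutes with completion, and it respects the grading by indices. So assertions (1)--(3) hold at level $K$.

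For (4), we may pass to deep levels. An element of $H$ preserves the modules $M_k$. By Lemma \ref{rigid}, it induces maps between the schemes $\cX_\Phi$, and hence between their toric embeddings. So if $s'$ maps to $s$, pull-back carries $R_s$ into $R_{s'}$. The induced rational map is therefore regular everywhere.

\begin{proof}[Proof of assertion (5)]
By (3) and Artin approximation, $\cS_K\subset\cS_K^\Sigma$ is \'etale locally isomorphic to $\cX\subset\cX(\sigma)$ near each point of $\cZ(\Phi,\sigma)$. Every orbit in $\cX$ has such a point in its closure. Translating by the torus, we see that every geometric point of $\cX$ shares an \'etale neighborhood with a point of $\cS_K$. If $\cX$ is a torsor and $\sigma$ is smooth, then $\cX$ and $\cX(\sigma)$ are both smooth over $\cC$, of the same relative dimension. This gives the last statement of (5).

Suppose that $\cS_K$ is smooth. Then so is $\cX$. The fixed scheme of a finite diagonalizable subgroup of $\bE$ is smooth over $\cO$ \cite[A.8.10]{CGP}. If the subgroup is non-trivial, this scheme has empty generic fiber, so it is empty. Thus the action is free, and $\cX\to\cC$ is a torsor.

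In general, the normalization of $\cS_K$ in a deeper level $K'_SK'^S$ is again a polarized $S$-model. By \eqref{mu}, it gives the same function $\mu_1$ on $Y_\Phi$. So Lemma \ref{rigid} gives maps between the schemes $\cX$ at different levels. We may assume that $K$ is a product of local factors. Let $\Pi$ be the finite set of primes dividing the order of some stabilizer at level $K$.

For $q\in\Pi$, let $\Lambda_q$ be the Lie algebra of a parahoric model of $G_{\Q_q}$, multiplied by a large power of $q$. For an integer $n$ with prime factors in $\Pi$, put
\[
K(n)=K^\Pi\prod_{q\in\Pi}\exp(n\Lambda_q)\subset K.
\]
Choose such an $n$ that kills all stabilizers at level $K(1)$. Then $\cX_{K(1)}/\bE[n]$ is a torsor under $\bE/\bE[n]$. Replacing $n$ by a power, we may also assume that the $\Pi$-component $w(n)_\Pi$ of $w(n)$ acts trivially on $Y_{\Phi,K(1)}$, for every cusp.

Every point of a Bruhat--Tits building lies in the apartment of a maximal split torus of a given parabolic subgroup. So, at each $q\in\Pi$, we may conjugate $w$ under $U(\Q_q)$ so that it grades the lattice
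\[
g\Lambda_qg^{-1}\cap\Lie Q=\Lambda_0\oplus\Lambda_{-1}\oplus\Lambda_{-2}.
\]
Conjugation by $w(n)$ carries $n\Lambda_0\oplus n\Lambda_{-1}\oplus n\Lambda_{-2}$ to $n\Lambda_0\oplus\Lambda_{-1}\oplus n^{-1}\Lambda_{-2}$. Hence translation by $w(n)_\Pi^{-1}$ defines a map
\[
\Xi_{K(n)}\to\Xi_{K(1)}/\bE[n].
\]
This map lies over the natural projection between the varieties $Y_\Phi$. It preserves good points, and it is equivariant for an isomorphism of tori. A power of $\cL_\Phi$ descends to an ample bundle on $\cX_{K(1)}/\bE[n]$. So by Lemmas \ref{gauss} and \ref{rigid}, the map extends to $\cX_{K(n)}\to\cX_{K(1)}/\bE[n]$. The torus acts freely on the target, and hence on the source.
\end{proof}

This completes the proof of Theorem \ref{main}. We end by showing that its assertion (5) cannot hold at every level.

\begin{eg}\label{example}
Let $G=\mathrm{GL}_2$, $p=2$ and $S=\{3\}$. Let $\chi$ be the character of $\Z_2^\times$ that corresponds to $\Q(\sqrt2)$, and let $\operatorname{sgn}$ be the sign character of $\mathrm{GL}_2(\mathbb{F}_2)$. Take $K_2=\ker(\operatorname{sgn}\cdot\,\chi\circ\det)\subset\mathrm{GL}_2(\Z_2)$, and take full level $3$ away from $2$. Then $\Sh_K$ is obtained from the modular curve of level $3$ by extracting a square root of $2\Delta$, where $\Delta$ is the discriminant. Let $\cS_K$ be the normalization of the usual model.

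At the cusp $\infty$ we have $C_\Phi=\Spec\Q_2(\zeta_3)$, and $\Xi_\Phi$ is the multiplicative group with coordinate $x=(2q^{1/3})^{1/2}$. The good points are those with $|q|=1$, so
\[
\cX_\Phi=\Spec\Z_2[\zeta_3][q^{\pm1/3},x]/(x^2-2q^{1/3}).
\]
Its special fiber is not reduced, and $\mu_2$ fixes the subscheme $x=0$. So $\cX_\Phi$ is not a torsor over $\cC_\Phi=\Spec\Z_2[\zeta_3]$.
\end{eg}

\end{document}
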